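# The Euclidean factor theorem for groups quasi-isometric to CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caprace and Monod proved that a lattice of a proper, minimal, cocompact CAT(0) space $X$ commensurates a subgroup $\mathbb Z^n$, where $n$ is the dimension of the Euclidean factor of $X$, and that $n$ is the largest such rank. We prove this for every finitely generated group quasi-isometric to $X$, with no action on a CAT(0) space assumed. If the group is residually finite, $\mathbb Z^n$ is virtually central. We also prove that all quasi-isometries between such spaces preserve the Euclidean factor.

## 1. Introduction

Call a proper CAT(0) space $X$ *admissible* if its isometry group acts cocompactly and minimally, that is, with no proper non-empty invariant closed convex subset. Every proper CAT(0) space with cocompact isometry group has a cobounded admissible convex subspace.

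Write $X=E\times Y$, where $E=\mathbb R^n$ is the maximal Euclidean factor, and let $\pi:X\to Y$ be the projection. Isometries preserve this splitting [BH, II.6.15], so $Y$ is admissible.

### Known results

The Euclidean Factor Theorem [CM, Theorem 2] concerns a lattice $\Gamma$ in a closed, minimal, cocompact group of isometries of $X$. It says that $\Gamma$ commensurates a subgroup $\mathbb Z^n$ and that $n$ is the largest such rank. If $\Gamma$ is finitely generated, a normal $\mathbb Z^k$ virtually splits off. So does $\mathbb Z^n$ if $\Gamma$ is also residually finite. The latter fails without residual finiteness, by Leary–Minasyan [LM].

To our knowledge, the best previous results for quasi-isometries all restrict $Y$.

* Kapovich–Kleiner–Leeb [KKL] proved that quasi-isometries preserve the Euclidean factor when the other factors have their coarse types I or II. Roughly, these are rank one spaces, and higher rank symmetric spaces or buildings. Applying this to general CAT(0) spaces requires rank rigidity.
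* Kleiner–Leeb [KLe] described the groups quasi-isometric to $\mathbb R^n\times Y$ when $Y$ is a symmetric space.
* Margolis [M1] did so when $Y$ is a non-elementary hyperbolic, locally finite, vertex-transitive graph, not necessarily CAT(0). He obtained a commensurated $\mathbb Z^n$, virtually central in the residually finite case.
* For $Y$ a point, Cavallucci–Sambusetti [CS] show that a proper, cocompact, geodesically complete CAT(0) space quasi-isometric to $\mathbb R^n$ is isometric to it.

### New results

We allow every admissible space. "Uniformly close" means at uniformly bounded Hausdorff distance.

**Theorem A.** *Let $f:E\times Y\to E'\times Y'$ be a quasi-isometry of admissible spaces. There is a quasi-isometry $f_Y:Y\to Y'$ such that $f(E\times\{y\})$ is uniformly close to $E'\times\{f_Y(y)\}$. All constants depend only on the spaces and the constants of $f$. In particular $\dim E=\dim E'$.*

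Let $\Gamma$ have a finite symmetric generating set $S$, and let $H\cong\mathbb Z^k$ be a commensurated subgroup. Conjugation defines $\rho_H:\Gamma\to \mathrm{GL}_k(\mathbb Q)$. We make $\Gamma/H$ a locally finite graph by joining $xH$ to $xsH$ for $x\in\Gamma$ and $s\in S$. Its metric is comparable to the Hausdorff distance between cosets.

**Theorem B.** *Let $X=\mathbb R^n\times Y$ be admissible, $\Gamma$ a finitely generated group, and $\phi:\Gamma\to X$ a quasi-isometry. Then $\Gamma$ has an undistorted commensurated subgroup $A\cong\mathbb Z^n$ with the following properties.*

1. *The map $\phi$ sends the cosets $xA$ uniformly close to fibres $\mathbb R^n\times\{y\}$. The graph $\Gamma/A$ is quasi-isometric to $Y$, and $\rho_A(\Gamma)$ preserves an inner product.*
2. *Every commensurated virtually polycyclic subgroup of $\Gamma$ is virtually contained in $A$. In particular, $n$ is the largest $k$ such that $\Gamma$ commensurates a subgroup $\mathbb Z^k$.*
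3. *For every commensurated $H\cong\mathbb Z^k$, some quasi-isometry $\Gamma\to\mathbb R^k\times(\mathbb R^{n-k}\times Y)$ sends the cosets of $H$ uniformly close to the $\mathbb R^k$-fibres. If $H$ is normal, a finite index subgroup of $\Gamma$ centralises it.*
4. *If $\rho_A(\Gamma)$ is finite, then $A$ can be chosen normal in $\Gamma$ and central in a finite index subgroup. This holds whenever $n\le1$ or $\Gamma$ is residually finite.*

**Corollary C.**

1. *A finitely generated group $\Gamma$ is quasi-isometric to the admissible space $\mathbb R^n\times Y$ if and only if it commensurates some $A\cong\mathbb Z^n$ such that $\rho_A(\Gamma)$ is bounded, $\Gamma/A$ is quasi-isometric to $Y$, and $\Gamma\to\Gamma/A$ has a Lipschitz section.*
2. *Let $G$ be a CAT(0) group and $G'$ any finitely generated group. If $G\times\mathbb Z^k$ and $G'\times\mathbb Z^k$ are quasi-isometric, so are $G$ and $G'$.*
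3. *For any lattice as in [CM], uniform or not, the largest rank of a commensurated free abelian subgroup depends only on the quasi-isometry type of $X$.*

**Scope.** Cocompact lattices are quasi-isometric to $X$, and it is this case of [CM] that Theorem B extends. For non-uniform lattices we add only Corollary C(3). Unlike [CM], we make no claim about infinitely generated abelian subgroups.

The algebraic splittings of [CM] cannot be retained in (3) and (4). The fundamental group of the unit tangent bundle of a closed hyperbolic surface is residually finite and quasi-isometric to $\mathbb R\times\mathbb H^2$, but it does not virtually split.

**Method.** Section 2 detects $E$ using top-dimensional flats. Sections 3 and 4 replace the flat torus theorem, which is unavailable without an action. We show that exponential distortion of a commensurated $\mathbb Z^k$ would produce, through real and $p$-adic Lyapunov exponents, an essential top-dimensional sphere in an asymptotic cone. Section 5 constructs $A$ using approximate groups.

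## 2. Quasi-isometries preserve the Euclidean factor

A $K$-quasi-isometry or $K$-quasi-isometric embedding has all its constants equal to $K\ge1$. Let $r$ be the maximal dimension of a flat in $X$. If $r=0$, then $X$ is a point and everything is trivial, so assume $r\ge 1$. We use Kleiner's theorem [Kl, Theorems A and C]:

**(K)** *Every asymptotic cone of $X$ is a CAT(0) space whose compact subsets have covering dimension at most $r$.*

**Lemma 2.1.** *Let $Z$ be an asymptotic cone of $X$, let $0\le m\le r$, and let $\Phi:\mathbb S^m\times\mathbb R^{r-m}\to Z$ be continuous. Suppose the slices $\Phi(\mathbb S^m\times\{y\})$ have uniformly bounded diameter and leave every bounded set as $y\to\infty$. Then there is no non-empty open set $O$ with $\Phi^{-1}(\Phi(z))=\{z\}$ for all $z\in O$.*

*Proof.* Suppose $O$ exists. We may take it to be a small coordinate ball. For a large closed ball $Q\subset\mathbb R^{r-m}$, write
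$$\mathbb S^r=(\mathbb S^m\times Q)\cup(B^{m+1}\times\partial Q).$$
The second piece is empty if $m=r$. Fix $s_0\in\mathbb S^m$. Extend $\Phi|_{\mathbb S^m\times Q}$ to $\Psi:\mathbb S^r\to Z$ by coning each $\Phi(\cdot,y)$, $y\in\partial Q$, geodesically to $\Phi(s_0,y)$. For large $Q$ these cones miss $\Phi(O)$.

The degree one map $\mathbb S^r\to\mathbb S^r$ that collapses the complement of $O$ therefore factors as $\kappa\circ\Psi$, with $\kappa$ continuous on $\Psi(\mathbb S^r)$. Extend $\Psi$ over $B^{r+1}$ by coning. Its image has dimension at most $r$, so $\kappa$ extends over that image [HW, Theorem VI.4]. Thus $\kappa\circ\Psi$ is null-homotopic, a contradiction. ∎

The next lemma is a form of the known stability of top-dimensional quasiflats [LS, KLa, HKS].

**Lemma 2.2.** *For every $K$ there is $D$ with the following property. If $f,f':\mathbb R^r\to X$ are $K$-quasi-isometric embeddings and $\operatorname{im}f$ lies within bounded distance of $\operatorname{im}f'$, then it lies within distance $D$ of it.*

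*Proof.* Otherwise there are pairs $f_i,f_i'$ with $D_i=\sup_u d(f_i(u),\operatorname{im}f_i')$ finite and tending to infinity. After translating parameters, $d(f_i(0),\operatorname{im}f_i')\ge D_i/2$ and $d(f_i(0),f_i'(0))\le2D_i$.

Pass to the cone with base points $f_i(0)$ and scales $D_i$. We get bi-Lipschitz embeddings $\psi,\psi'$ of $\mathbb R^r$ such that $\operatorname{im}\psi$ is within distance $1$ of $\operatorname{im}\psi'$, and $d(\psi(0),\operatorname{im}\psi')\ge1/2$. Choosing values on $\mathbb Z^r$ and interpolating gives a continuous $h:\mathbb R^r\to\mathbb R^r$ with $d(\psi,\psi'h)$ bounded. The pair $\psi,\psi'h$ contradicts Lemma 2.1 with $m=0$. ∎

**Lemma 2.3.** *Let $\mathcal F$ be a non-empty $\mathrm{Is}(Y)$-invariant family of flats in $Y$, and let $\theta:[0,\infty)\to[0,\infty)$ be increasing. Then $d(x,y)$ is bounded over all pairs $x,y\in Y$ satisfying*
$$d(y,F)\le\theta(d(x,F))\quad\text{and}\quad d(x,F)\le\theta(d(y,F))\qquad\text{for all }F\in\mathcal F.$$

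*Proof.* Suppose $(x_i,y_i)$ are such pairs with $d(x_i,y_i)\to\infty$. Choose isometries $g_i,g_i'$ such that the sequences $g_ix_i$ and $g_i'y_i$ are bounded. After passing to a subsequence, $g_iy_i\to\eta$ and $g_i'x_i\to\eta'$ in $\partial Y$. These two sequences stay within bounded distance of each $F\in\mathcal F$. So $\eta,\eta'$ lie in the closed invariant set $C=\bigcap_{F\in\mathcal F}\partial F$.

Fix $F_0\in\mathcal F$ and regard $C$ as a subset of the unit sphere of $F_0$. Tits geodesics of length less than $\pi$ are unique, so $C$ contains the short arc between any two of its non-antipodal points.

Suppose $C$ contains an antipodal pair. The union of all lines with these endpoints is closed and convex, and it splits off a factor $\mathbb R$ [BH, II.2.14]. It contains every $F\in\mathcal F$. Hence it contains their closed convex hull, which is $Y$ by minimality. This is impossible, since $Y$ has no Euclidean factor.

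So the cone over $C$ is convex and contains no line, and $0\notin\operatorname{conv}C$. Let $u$ be the point of $\operatorname{conv}C$ nearest to $0$. Then $\xi=u/|u|$ lies in $C$, and $\langle\xi,c\rangle\ge|u|>0$ for all $c\in C$. Isometries of $C$ extend orthogonally to its span, so $\mathrm{Is}(Y)$ fixes $\xi$.

Let $b$ be a Busemann function of $\xi$. Differences of its values are $\mathrm{Is}(Y)$-invariant, and $b=-\langle\xi,\cdot\rangle+\text{const}$ on $F_0$. Since $\langle\xi,\eta\rangle>0$,
$$b(y_i)-b(x_i)=b(g_iy_i)-b(g_ix_i)\to-\infty.$$
Using $\eta'$ instead gives $b(x_i)-b(y_i)\to-\infty$, a contradiction. ∎

**Proposition 2.4.** *For every $K$ there is $D'$ such that every $K$-quasi-isometry $g$ of $X$ at finite distance from the identity satisfies $d(\pi gx,\pi x)\le D'$ for all $x$.*

*Proof.* Let $x$ lie in an $r$-flat $\tilde F$. By Lemma 2.2, the convex function $e\mapsto d(x+e,\tilde F)$ on $E$ is bounded, hence zero. So every $r$-flat has the form $E\times F$. Let $\mathcal F$ be the family of these flats $F$.

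By Lemma 2.2, $g(E\times F)$ and $E\times F$ have Hausdorff distance at most $D$. So the pair $\pi x,\pi gx$ satisfies the hypothesis of Lemma 2.3 with $\theta(t)=K(t+D+K)$. ∎

*Proof of Theorem A.* Let $\bar f$ be a coarse inverse of $f$, and let $t_e$ be translation by $e\in E$. The maps $ft_e\bar f$ are quasi-isometries with uniform constants, each at finite distance from the identity. By Proposition 2.4, the sets $\pi'f(E\times\{y\})$ have uniformly bounded diameter. The same holds for $\bar f$.

Hence $f_Y(y)=\pi'f(0,y)$ and the analogous map $\bar f_Y$ are coarsely Lipschitz and coarsely inverse. The two diameter bounds give the two inclusions needed for the Hausdorff estimate. Thus $E$ and $E'$ are quasi-isometric, so their dimensions agree. ∎

Given any metric space $M$ and a quasi-isometry $\phi:M\to X$, put
$$\delta(a,b)=\sup_{g\in\mathrm{Is}(M)}d(\pi\phi(ga),\pi\phi(gb)).$$

**Corollary 2.5.** *The function $\delta$ is an $\mathrm{Is}(M)$-invariant pseudometric, and $\pi\phi:(M,\delta)\to Y$ is a quasi-isometry. There is $D_0$ such that, for $g\in\mathrm{Is}(M)$, the quantity $\sup_a\delta(a,ga)$ is either infinite or at most $D_0$.*

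*Proof.* Isometries of $M$ induce quasi-isometries of $X$ with uniform constants. By Theorem A they induce such maps of $Y$, which gives the first assertion. The second is Proposition 2.4 applied to $Y$. ∎

## 3. A model space

In this section $\Gamma=\langle S\rangle$ is any finitely generated group, $H=\mathbb Z^k$ is commensurated, and $\rho=\rho_H$. A *place* is a prime or $\infty$, and $\mathbb Q_\infty=\mathbb R$. On $\mathbb Q_p^k$ we use the maximum norm, and we set
$$\|w\|_x=\|\rho(x)^{-1}w\|\qquad(x\in\Gamma).$$

The following graph is a concrete version of a construction of Margolis [M2]. Let $V=\mathbb R^k$. The vertex set $M$ is the quotient of $\Gamma\times V$ by
$$[xh,v]=[x,v+\rho(x)h]\qquad(h\in H).$$
Join $[x,v]$ to $[xs,v]$ for $s\in S$, and to $[x,v+w]$ whenever $\|w\|_x\le1$. This graph is connected. It maps onto $\Gamma/H$, and we call the point preimages *fibres*. Put $o=[1,0]$.

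The groups $\Gamma$ and $V$ act isometrically by $\gamma[x,v]=[\gamma x,\rho(\gamma)v]$ and $\tau_w[x,v]=[x,v+w]$. We have $ho=\tau_ho$ for $h\in H$, and
$$\gamma\tau_w\gamma^{-1}=\tau_{\rho(\gamma)w}.\tag{3.1}$$

**Lemma 3.1.** *The map $x\mapsto xo$ is an injective quasi-isometry $\Gamma\to M$ with $1$-dense image. Every ball meets finitely many fibres, and $\{w\in V:d(o,\tau_wo)\le R\}$ is bounded for every $R$.*

*Proof.* Injectivity is immediate. Density holds because $H$ is $1$-dense in $V$.

The neighbours of $[x,v]$ along edges of the first kind are the points $[xhs,v-\rho(x)h]$ with $h\in H$ and $s\in S$. Such a point depends on $h$ only modulo the finite index subgroup $H\cap sHs^{-1}$. By induction, each ball lies in a set $\{[x,v]:x\in T,\ \|v\|\le C\}$ with $T$ finite. This proves the last two claims and shows that $\Gamma$ acts metrically properly. The Švarc–Milnor lemma gives the rest. ∎

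**Lemma 3.2** (compare [KLe, M1]). *If $\rho(\Gamma)$ is bounded in $\mathrm{GL}(V)$ and $\sigma:\Gamma/H\to\Gamma$ is a Lipschitz section, then $(v,b)\mapsto\tau_v\sigma(b)o$ is a quasi-isometry $V\times\Gamma/H\to M$.*

*Proof.* The map is bijective. It is coarsely Lipschitz because the norms $\|\cdot\|_x$ are uniformly equivalent.

Suppose $(v,b)$ and $(v',b')$ have adjacent images. Then $d(b,b')\le1$, so $\tau_{v-v'}$ moves $\sigma(b)o$ a uniformly bounded distance. By (3.1) and Lemma 3.1, $\|v-v'\|$ is uniformly bounded. So the inverse map is Lipschitz. ∎

### $p$-adic translations

Fix a torsion-free abelian subgroup $\Lambda$ with $H\le\Lambda\le\Gamma$ and $\Lambda/H$ torsion, and view it inside $\mathbb Q^k$. We take $\Lambda=H$ except when treating residual finiteness.

The group $\Lambda$ acts isometrically on $M$ by
$$l*[x,v]=[lx,v-l],$$
and this action commutes with $V$. The element $l$ preserves the fibre over $xH$ exactly when $x^{-1}lx\in H$. In that case $x^{-1}lx=\rho(x)^{-1}l$, and $l$ fixes the fibre pointwise.

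So every vertex stabiliser contains a finite index subgroup of $H$. The action therefore extends by continuity to the closure $\hat\Lambda$ of $\Lambda$ in $\mathbb A_f^k$, where $\mathbb A_f$ denotes the finite adeles.

For a prime $p$, let $\Lambda_p=\hat\Lambda\cap\mathbb Q_p^k$. It contains $\mathbb Z_p^k$. Write $\tau_w$ for the action of $w\in\Lambda_p$, and put $\Lambda_\infty=V$. **All these translations, at all places, commute.**

Call a place $q$ *equivariant* if $q=\infty$ or $\Lambda$ is normal in $\Gamma$. Then $\Lambda_q$ is $\rho$-invariant and (3.1) holds on it.

**Lemma 3.3.**

(a) *If $q$ is equivariant, $w\in\mathbb Q_q^k$ and $\|w\|_x\le1$, then $w\in\Lambda_q$ and $d(xo,\tau_wxo)\le1$.*

(b) *For each prime $p$ there is $\varepsilon>0$ with the following property. If $w\in\mathbb Z_p^k$ and $\|w\|_y\le\varepsilon$ for all $y$ on an edge path in $\Gamma$ from $1$ to $x$, then $\tau_wxo=xo$.*

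(c) *There is a constant $C_0$ with the following property. Let $p$ be any place, and let $\Sigma\subset\Lambda_p$ have pairwise $\|\cdot\|_x$-distances greater than $1$. Then a ball of radius $R\ge1$ contains $\tau_wxo$ for at most $e^{C_0R}$ elements $w\in\Sigma$.*

*Proof.* (a) This is clear for $x=1$, and (3.1) gives the general case.

(b) Choose $\nu\ge1$ with $s^{-1}(\nu H)s\subset H$ for all $s\in S$, and put $\varepsilon=|\nu|_p$. If $h\in H$ is close enough to $w$ in $\mathbb A_f^k$, then $\rho(y)^{-1}h\in\nu\hat{\mathbb Z}^k\cap\mathbb Q^k=\nu H$ for every $y$ on the path. Induction along the path gives $y^{-1}hy=\rho(y)^{-1}h\in\nu H$. So $h*xo=xo$, and hence $\tau_wxo=xo$.

(c) By Lemma 3.1, the ball is covered by $e^{O(R)}$ unit balls centred in $\Gamma o$. It suffices to bound the count for one of these.

Let $p=\infty$. If $\tau_wxo$ and $\tau_{w'}xo$ lie in one unit ball, then $\|w-w'\|_x$ is uniformly bounded, by (3.1) and Lemma 3.1. Separation then bounds the count.

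Let $p$ be prime. If $\tau_wxo$ and $\tau_{w'}xo$ lie in one fibre, then $w-w'$ is a limit of elements of $\rho(x)H$. So $\|w-w'\|_x\le1$, and $w=w'$. A unit ball meets boundedly many fibres, which bounds the count. ∎

## 4. Commensurated abelian subgroups lie along $E$

Keep the notation of Section 3, and assume that $\Gamma$ is quasi-isometric to $X$. Let $\mathcal P$ be a finite set of places containing $\infty$ and all primes that divide denominators in $\rho(S)$.

We use Oseledets' theorem over local fields ([Ra]; [Ma, V.2]) in the following form. Let $\alpha$ be a measurable linear cocycle over an invertible probability-preserving map, with $\alpha(\pm1,\cdot)$ bounded. Then almost everywhere the vector space is the direct sum of measurable invariant subspaces
$$\{v:\ \lim_{j\to\pm\infty}j^{-1}\log\|\alpha(j,\cdot)v\|=\chi\}\cup\{0\}.$$
The exponents $\chi$, counted with multiplicity, sum to $\lim j^{-1}\log|\det\alpha(j,\cdot)|$. The passage to $\mathbb Z^r$ is standard, and we include it.

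**Lemma 4.1.** *There are a quasi-isometric embedding $f:\mathbb Z^r\to\Gamma$ with $f(0)=1$, bases $(v_{p,j})_{j\le k}$ of $\mathbb Q_p^k$ for $p\in\mathcal P$, and linear forms $\lambda_{p,j}$ on $\mathbb R^r$ such that*
$$\log\|v_{p,j}\|_{f(u)}=\lambda_{p,j}(u)+o(|u|),\qquad\sum_{p,j}\lambda_{p,j}=0 .$$

*Proof.* For large $K$, the space $\Omega$ of $K$-quasi-isometric embeddings $f:\mathbb Z^r\to\Gamma$ with $f(0)=1$ is non-empty and compact. The group $\mathbb Z^r$ acts on it by $(u\cdot f)(z)=f(u)^{-1}f(u+z)$. Choose an ergodic invariant probability measure $\mu$. Then $\alpha(u,f)=\rho(f(u))^{-1}$ is a cocycle.

Fix $p$. For $0\ne v\in\mathbb Q_p^k$, the function $u\mapsto\log\|\alpha(u,f)v\|$ is Lipschitz, uniformly in $f$ and $v$. So the Oseledets subspaces of any one element $u$ are invariant under all of $\mathbb Z^r$. By ergodicity their exponents and dimensions are constant.

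Choose a measurable $\mathbb Z^r$-invariant splitting of $\Omega\times\mathbb Q_p^k$ with the largest number of non-zero summands. By maximality, each $u$ has a single exponent $\lambda_B(u)$ on each summand $B$. Birkhoff's theorem gives
$$\dim B\cdot\lambda_B(u)=\int\log\operatorname{Jac}\big(\alpha(u,f)|_{B_f}\big)\,d\mu(f),$$
where Haar measures give unit balls mass one. The right side is additive in $u$, so $\lambda_B$ is linear.

For almost every $f$ and all $0\ne v\in B_f$, the required asymptotic formula holds along every rational ray. The Lipschitz bound makes it uniform in the direction. Choose bases adapted to the splittings at such an $f$.

Finally, $\sum_j\lambda_{p,j}(u)=\int\log|\det\alpha(u,f)|_p\,d\mu(f)$. The sum of these integrals over $\mathcal P$ vanishes by the product formula. ∎

The sphere constructed next is modelled on the cycles used to prove exponential filling bounds in solvable and arithmetic groups; compare [E+, Chapter 10].

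**Proposition 4.2.** *If $q$ is an equivariant place, then every eigenvalue of every $\rho(\gamma)$ in $\overline{\mathbb Q}_q$ has absolute value $1$.*

*Proof.* Suppose not. Let $U\subset\mathbb Q_q^k$ be the span of the vectors $v$ such that $\rho(\gamma)^jv\to0$ for some $\gamma\in\Gamma$. This subspace is non-zero and invariant.

For such a vector $v$ the convergence is exponential. So for each scalar $t$ there is $x$ of length $O(\log(2+|t|))$ with $\|tv\|_x\le1$. Apply Lemma 3.3(a) to a basis of such vectors. We get $U\subset\Lambda_q$ and
$$d(o,\tau_wo)\le C\log(2+\|w\|)\qquad(w\in U).\tag{4.1}$$
Now apply Lemma 4.1 with $q\in\mathcal P$.

**Step 1: a prism.** For $0\le j\le m$ we choose a place $p_j$, a vector $v_j\in\mathbb Q_{p_j}^k$, a form $\lambda_j$ and a number $c_j$.

*Case 1: all the forms $\lambda_{q,j}$ vanish.* Take $m=0$, $p_0=q$, $0\ne v_0\in U$, $\lambda_0=0$ and $c_0=-1$.

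*Case 2: some form $\lambda_0$ at the place $p_0=q$ is non-zero.* Then $-\lambda_0$ is the sum of the remaining forms of Lemma 4.1. By Carathéodory's theorem for cones, $-\lambda_0=\sum_{j=1}^ma_j\lambda_j$, where $a_j>0$ and $\lambda_1,\dots,\lambda_m$ are linearly independent forms from that list. Thus $1\le m\le r$. Let $v_j,p_j$ be the corresponding vectors and places. Put $c_1=\dots=c_m=1$ and $c_0=-1-\sum_{j\ge1}a_j$.

In both cases put $a_0=1$. The affine functions $s_j=a_j(\lambda_j-c_j)$ sum to $1$. So
$$P=\{u\in\mathbb R^r:\lambda_j(u)\ge c_j\text{ for all }j\}$$
is affinely isomorphic to $\Delta^m\times\mathbb R^{r-m}$, with barycentric coordinates $s_j$ on the simplex $\Delta^m$. Fix $u_*\in P$ with all $s_j(u_*)>0$, taking $u_*=0$ in Case 1.

**Step 2: commuting isometries of a cone.** Let $Z$ be an asymptotic cone of $M$ with base point $o$ and scales $i=1,2,\dots$. It is bi-Lipschitz homeomorphic to a cone of $X$. The formula $\psi(u)=(f(\lfloor iu\rfloor)o)_i$ defines a bi-Lipschitz embedding $\psi:\mathbb R^r\to Z$. Put
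$$I_j(i)=\{tv_j:\ t\in\mathbb Q_{p_j},\ |t|\le e^{-c_ji}\}.$$

For large $i$ this set lies in $\Lambda_{p_j}$. For $j\ge1$ this is because it shrinks to $0$. For $j=0$, use $U\subset\Lambda_q$ in Case 1. In Case 2, use Lemma 3.3(a) and $\inf_x\|v_0\|_x=0$. Now let $w\in I_j(i)$.

In Case 1, $\|\rho(f(z))^{-1}\|\le e^{o(|z|)}$ at the place $q$. By (3.1) and (4.1), $\tau_w$ moves $f(\lfloor iu\rfloor)o$ by at most $Ci+o(i)$ for each fixed $u$. Here $C$ is independent of $u$.

In Case 2, fix $u$ with $\lambda_j(u)<c_j$. We claim that $\tau_w$ moves $f(\lfloor iu\rfloor)o$ by at most $1$ for large $i$. If $j=0$ or $p_j=\infty$, this is Lemma 3.3(a). Otherwise take an edge path from $1$ to $f(\lfloor iu\rfloor)$ within bounded distance of $\{f(\lfloor tu\rfloor):0\le t\le i\}$. Along it,
$$\log\|w\|_y\le i\big(\max(0,\lambda_j(u))-1\big)+o(i)\longrightarrow-\infty,$$
so Lemma 3.3(b) applies.

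These estimates are uniform in $w$. They also show that $\tau_w$ moves $o$ by $O(i)$. So any choices $w_j(i)\in I_j(i)$ define commuting isometries $g_0,\dots,g_m$ of $Z$. In Case 1, $g_0$ has bounded displacement on $\operatorname{im}\psi$. In Case 2, $g_j$ fixes $\psi(\{\lambda_j\le c_j\})$ pointwise.

**Step 3: general position.** Write $g_J=\prod_{j\in J}g_j$. We choose the $w_j(i)$ so that, for some $\eta>0$,
$$d(g_J\psi(u_*),\operatorname{im}\psi)\ge\eta\qquad\text{for all }\emptyset\ne J\subset\{0,\dots,m\}.\tag{4.2}$$

Let $x_i=f(\lfloor iu_*\rfloor)$. In the norm $\|\cdot\|_{x_i}$, the set $I_j(i)$ is a ball in a line, of radius $\exp\big(i(\lambda_j(u_*)-c_j)+o(i)\big)$. So for some $\beta>0$ and all large $i$, it contains a finite set of at least $e^{\beta i}$ points at mutual distances greater than $1$. Choose the $w_j(i)$ independently and uniformly from these sets.

Fix $J\ne\emptyset$ and $z\in\mathbb Z^r$. Condition on all the choices except one with index in $J$. Since the translations commute, Lemma 3.3(c) gives
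$$\mathbb P\Big[d\Big(\prod_{j\in J}\tau_{w_j(i)}x_io,\ f(z)o\Big)\le\eta i\Big]\le e^{(C_0\eta-\beta)i}.$$
The random point lies within $O(i)$ of $o$, so only $O(i^r)$ values of $z$ matter. Take $\eta<\beta/C_0$. For large $i$, some choice avoids all these events, and (4.2) follows.

**Step 4: the sphere.** Realise $\mathbb S^m$ as $\{s\in\mathbb R^{m+1}:\sum|s_j|=1\}$. Using the coordinates on $P$, define
$$\Phi(s,y)=g_{J(s)}^{-1}\,\psi\big((|s_0|,\dots,|s_m|),y\big),\qquad J(s)=\{j:s_j<0\}.$$
This is continuous, because the $g_j$ commute and $g_j$ fixes the image of the face $s_j=0$.

For $m\ge1$, each slice is a connected union of $2^{m+1}$ sets of uniformly bounded diameter. For $m=0$, the slices are uniformly bounded by Step 2. The slices go to infinity with $y$.

By (4.2), all points near $u_*$ in the positive orthant are the unique preimages of their images. This contradicts Lemma 2.1. ∎

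**Proposition 4.3.** *If $\phi:\Gamma\to X$ is a quasi-isometry and $H\cong\mathbb Z^k$ is commensurated, then $\pi\phi(H)$ is bounded.*

*Proof.* Extend $\phi$ from $\Gamma o$ to a quasi-isometry $M\to X$, and use the pseudometric $\delta$ of Corollary 2.5. The function $\ell(v)=\delta(o,\tau_vo)$ on $V$ is symmetric, subadditive and locally bounded. Hence
$$W=\{v:\ell\text{ is bounded on }\mathbb Rv\}$$
is a subspace on which $\ell$ is bounded. It is $\rho$-invariant by (3.1). Since $ho=\tau_ho$ for $h\in H$, it suffices to prove $W=V$.

Otherwise choose an invariant subspace $W'\supsetneq W$ with $W'/W$ irreducible. By Proposition 4.2, the image of $\Gamma$ in $\mathrm{GL}(W'/W)$ has bounded traces. It spans a semisimple real algebra, on which the trace form is non-degenerate. Pairing with a basis of group elements shows that the image is bounded.

So for $v\in W'$, the orbit $\rho(\Gamma)v$ lies within bounded distance of $W$. Therefore $\delta(xo,\tau_vxo)=\ell(\rho(x)^{-1}v)$ is bounded in $x$, and $\tau_v$ has bounded $\delta$-displacement on $M$. Corollary 2.5 gives $\ell(v)\le D_0$ for all $v\in W'$. Hence $W'\subset W$, a contradiction. ∎

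## 5. Construction of $A$

We use the theorem of Breuillard–Green–Tao [BGT, Corollary 1.7]: *a finite non-empty subset $B$ of a group with $|B^2|\le K|B|$ is covered by $O_K(1)$ right cosets of a virtually nilpotent subgroup.* Its use to extract subgroups from polynomial growth follows [Hr, BGT].

We also use three standard facts [Gu, Pa, Co]. In the first two, $N$ is a finitely generated torsion-free nilpotent group with a word metric.

* **(N1)** There is $C$ with $|a^j|_N\le C\sqrt j\,(|a|_N+1)$ for all $a\in[N,N]$ and $j\ge1$. This follows from Guivarc'h's estimate of word length in exponential coordinates.
* **(N2)** Every asymptotic cone of $N$ based at $1$ is a simply connected nilpotent Lie group under termwise multiplication.
* **(N3)** A simply connected nilpotent Lie group whose degree of growth equals its dimension is abelian.

Let $\phi:\Gamma\to X$ be a quasi-isometry. Apply Corollary 2.5 to the space $\Gamma$, and put $T_R=\{x:\delta(1,x)\le R\}$. These sets are symmetric, and $T_RT_{R'}\subset T_{R+R'}$.

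There is $R_0$ such that, for each $R\ge R_0$, the sets $\phi(xT_R)$ are uniformly close to the fibres $E\times\{\pi\phi(x)\}$. So these $T_R$ are quasi-isometric to $\mathbb R^n$ in the word metric of $\Gamma$, and they are at finite Hausdorff distance from each other.

Call a subgroup $N$ *large* if finitely many right cosets of $N$ cover $T_{R_0}$, or equivalently each $T_R$. Finite intersections and finite index subgroups of large subgroups are large. So are conjugates, because $\gamma^{-1}T_R\gamma\subset T_{R+2\delta(1,\gamma)}$.

Suppose $N$ is large and $R\ge2R_0$. Choosing coset representatives in $T_{R_0}$ shows that $N\cap T_R$ is at finite Hausdorff distance from $T_{R_0}$. So it is quasi-isometric to $\mathbb R^n$, which gives:

$(*)$ *Points of $N\cap T_R$ at distance $d$ in $\Gamma$ are joined within $N\cap T_R$ by $O(d)$ steps of bounded length.*

**Step 1: a large commensurated nilpotent subgroup.** Let $B_t=\{x\in T_{R_0}:|x|\le t\}$. Both $|B_t|$ and $|B_t^2|$ are comparable to $t^n$. So $B_t$ is covered by $c$ right cosets of a virtually nilpotent subgroup $N_t$, with $c$ independent of $t$.

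Fix a non-principal ultrafilter on $\mathbb N$, and let $N_\infty$ consist of the elements lying in almost all $N_t$. Among any $c+1$ elements of $T_{R_0}$, two lie in the same right coset of $N_\infty$. So $N_\infty$ is large.

The group generated by $N_\infty\cap T_{2R_0}$ is also large, and it is finitely generated by $(*)$. It therefore lies in some $N_t$, and so it is virtually nilpotent.

Thus large, finitely generated, torsion-free nilpotent subgroups exist. Choose one, $N$, of least Hirsch length. Each $N\cap\gamma N\gamma^{-1}$ is large, so it has that same Hirsch length. It therefore has finite index in both $N$ and $\gamma N\gamma^{-1}$. Hence $N$ is commensurated.

**Step 2: $[N,N]\cap T_R$ is finite for every $R\ge2R_0$.** Suppose it contains elements $a_i$ with $t_i=|a_i|_N\to\infty$. Form the asymptotic cone of $N$ with scales $t_i$, and let $L$ be the ultralimit of $N\cap T_R$.

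The sets $N\cap T_R$, for $R\ge 2R_0$, are at finite Hausdorff distance from each other in $N$. So $L$ is independent of $R$, and it is therefore a closed subgroup. By $(*)$, the metrics of $N$ and $\Gamma$ are comparable on $N\cap T_R$. So $L$ is bi-Lipschitz homeomorphic to $\mathbb R^n$.

By (N2), $L$ is a simply connected nilpotent Lie group of dimension $n$. Its metric is left-invariant, proper and quasi-geodesic, hence quasi-isometric to a word metric. So $L$ has growth degree $n$. By (N3) it is the group $\mathbb R^n$, and the powers of any non-trivial element grow linearly.

However, $a=(a_i)\in L$ has $d(1,a)=1$, while $d(1,a^j)\le C\sqrt j$ by (N1). This is a contradiction.

**Step 3: conclusion.** Fix $g\in N$. By Step 2, the commutators $a^{-1}gag^{-1}$ with $a\in N\cap T_{2R_0}$ take finitely many values. So $N\cap T_{2R_0}$ lies in finitely many right cosets of the centraliser $C_N(g)$, and $C_N(g)$ is large.

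Intersecting over a finite generating set shows that the centre $A$ of $N$ is large. By minimality, $A$ has finite index in $N$. So $A$ is a commensurated free abelian group of finite rank.

By Proposition 4.3, $A\subset T_R$ for some $R$. Since $A$ is large, it is at finite Hausdorff distance from $T_{R_0}$. By $(*)$ it is undistorted. Hence it is quasi-isometric to $\mathbb R^n$, and $A\cong\mathbb Z^n$.

## 6. Proofs of Theorem B and Corollary C

**Part (1).** The cosets $xA$ are uniformly close to the sets $xT_{R_0}$, so $\phi$ sends them uniformly close to fibres. Comparing Hausdorff distances shows that $\Gamma/A$ is quasi-isometric to $Y$.

Since $A$ is undistorted, the stable length $\lim_j|a^j|/j$ extends to a norm on $A\otimes\mathbb R$. Stable length is invariant under conjugation, so $\rho_A(\Gamma)$ preserves this norm. Being relatively compact, it also preserves an inner product.

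**Part (2).** By Proposition 4.3, a commensurated $H\cong\mathbb Z^k$ lies in some $T_R$, and hence in finitely many right cosets of $A$. So $H$ is virtually contained in $A$. In particular, stable length defines a norm on $H\otimes\mathbb R$. Any subgroup normalising $H$ therefore acts on it through a finite group.

Now let $P$ be commensurated and virtually polycyclic. We may assume that it is torsion-free and polycyclic. Let $F$ be its Fitting subgroup. The commensurability classes of $F$ and of its lower central terms depend only on that of $P$, so these subgroups are commensurated.

If $F$ were non-abelian, its last non-trivial lower central term would be a commensurated free abelian subgroup of $[F,F]$. It would contain a non-trivial element of $A$. This contradicts (N1), because $A$ is undistorted.

So $F$ is abelian and virtually contained in $A$, and $C_P(F)$ has finite index in $P$. In a polycyclic group $C_P(F)\le F$. Hence $P$ is virtually contained in $A$.

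**Part (3).** In each coset of $A$, choose an element whose $\phi$-image is at uniformly bounded distance from $\{0\}\times Y$. This is a Lipschitz section of $\Gamma\to\Gamma/A$. Lemmas 3.1 and 3.2, applied to $A$, give a quasi-isometry $\Gamma\to V\times\Gamma/A$, where $V=A\otimes\mathbb R$.

By (2) we may replace $H$ with $H\cap A$. Then $V_H=H\otimes\mathbb R$ is a $\rho_A$-invariant subspace of $V$. We have $xho=\tau_{\rho_A(x)h}xo$ for $h\in H$, and $\rho_A$ is bounded. So the image of $xH$ is uniformly dense in a parallel copy of $V_H$. Splitting $V=V_H\oplus V_H^\perp$ gives the required quasi-isometry. The assertion about normal subgroups was proved in (2).

For Part (4) we need one more lemma, an application of the classical Smith theory argument.

**Lemma 6.1.** *For each prime $p$, the group $\Gamma$ has finitely many conjugacy classes of elements of order $p$.*

*Proof.* Otherwise take elements $g_i$ of order $p$, each shortest in its class, with $t_i=|g_i|\to\infty$. Then $d(x,g_ix)\ge t_i$ for all $x\in\Gamma$. So $(g_i)$ generates a free action of $G=\mathbb Z/p$ on an asymptotic cone $Z$ of $\Gamma$ with scales $t_i$.

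Take an odd $d>r$, and let $G$ act freely and linearly on $\mathbb S^d$. Since $Z$ is contractible, there is an equivariant map $\mathbb S^d\to Z$. Its image $Q$ has dimension at most $r$ by (K), and so does $Q/G$.

The classifying map $\mathbb S^d/G\to BG$ factors through $Q/G$ up to homotopy. So it vanishes on Čech cohomology $H^d(\,\cdot\,;\mathbb F_p)$. But the classifying map of a lens space is non-zero in this degree, a contradiction. ∎

**Part (4).** Suppose $\rho_A(\Gamma)$ is finite. Its kernel is finitely generated, and each generator centralises a finite index subgroup of $A$. So the kernel centralises a finite index subgroup $A_0\le A$. Replace $A$ by the intersection of the finitely many conjugates of $A_0$.

If $n\le1$, then $\rho_A(\Gamma)$ is finite by (1).

Now suppose $\Gamma$ is residually finite. As in [CM], we use the theorem of [CKRW]: in a finitely generated group, the profinite closure of a commensurated subgroup has a finite index subgroup that is normal in the whole group. The profinite closure of $A$ is abelian, by residual finiteness. So some finite index subgroup $H_1\le A$ has abelian normal closure $\Lambda_1$.

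Choose $\nu\ge1$ with $s(\nu H_1)s^{-1}\subset H_1$ for all $s\in S$. By induction, $x(\nu^{|x|}H_1)x^{-1}\subset H_1$ for all $x\in\Gamma$. So every element of $\Lambda_1/H_1$ has order dividing a power of $\nu$. Since $H_1$ is torsion-free, the same holds for every torsion element of $\Lambda_1$.

By Lemma 6.1 and residual finiteness, some finite index normal subgroup $\Gamma_0$ has no element of prime order dividing $\nu$. Then $\Lambda=\Lambda_1\cap\Gamma_0$ is torsion-free, abelian and normal in $\Gamma$. It is torsion modulo $H=H_1\cap\Gamma_0$, which has finite index in $A$.

For this pair $H\le\Lambda$, every place is equivariant. By Proposition 4.2, the eigenvalues of each $\rho_A(\gamma)$ have absolute value $1$ at every place. By Kronecker's theorem they are roots of unity. Since $\rho_A(\gamma)$ is orthogonal, it has finite order. By Schur's theorem a finitely generated torsion linear group is finite, so $\rho_A(\Gamma)$ is finite. ∎

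*Proof of Corollary C.* In (1), necessity follows from Theorem B(1) and the section constructed in Part (3). Sufficiency follows from Lemmas 3.1 and 3.2.

For (2), the group $G$ is quasi-isometric to an admissible space $\mathbb R^j\times Y$. So $G'\times\mathbb Z^k$ is quasi-isometric to $\mathbb R^{j+k}\times Y$. By Theorem B(3) with $H=\mathbb Z^k$, the quotient $G'$ is quasi-isometric to $\mathbb R^j\times Y$.

Statement (3) follows from Theorem A and [CM, Theorem 2(i)]. ∎

## References

* [BGT] E. Breuillard, B. Green, T. Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012).
* [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
* [CKRW] P.-E. Caprace, P. Kropholler, C. Reid, P. Wesolek, *On the residual and profinite closures of commensurated subgroups*, Math. Proc. Cambridge Philos. Soc. 169 (2020).
* [CM] P.-E. Caprace, N. Monod, *Erratum and addenda to "Isometry groups of non-positively curved spaces: discrete subgroups"*, arXiv, August 2019.
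* [Co] Y. Cornulier, *Asymptotic cones of Lie groups and cone equivalences*, Illinois J. Math. 55 (2011).
* [CS] N. Cavallucci, A. Sambusetti, *CAT(0) spaces quasi-isometric to Euclidean spaces*, arXiv:2603.23768.
* [E+] D. Epstein et al., *Word Processing in Groups*, Jones and Bartlett, 1992.
* [Gu] Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).
* [HKS] J. Huang, B. Kleiner, S. Stadler, *Morse quasiflats II*, arXiv:2003.08912.
* [Hr] E. Hrushovski, *Stable group theory and approximate subgroups*, J. Amer. Math. Soc. 25 (2012).
* [HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton, 1941.
* [KKL] M. Kapovich, B. Kleiner, B. Leeb, *Quasi-isometries and the de Rham decomposition*, Topology 37 (1998).
* [Kl] B. Kleiner, *The local structure of length spaces with curvature bounded above*, Math. Z. 231 (1999).
* [KLa] B. Kleiner, U. Lang, *Higher rank hyperbolicity*, Invent. Math. 221 (2020).
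* [KLe] B. Kleiner, B. Leeb, *Groups quasi-isometric to symmetric spaces*, Comm. Anal. Geom. 9 (2001).
* [LM] I. Leary, A. Minasyan, *Commensurating HNN extensions: nonpositive curvature and biautomaticity*, Geom. Topol. 25 (2021).
* [LS] U. Lang, V. Schroeder, *Quasiflats in Hadamard spaces*, Ann. Sci. École Norm. Sup. 30 (1997).
* [M1] A. Margolis, *Discretisable quasi-actions I: Topological completions and hyperbolicity*, arXiv:2207.04401.
* [M2] A. Margolis, *Model geometries of finitely generated groups*, arXiv:2207.10509.
* [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
* [Pa] P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983).
* [Ra] M. S. Raghunathan, *A proof of Oseledec's multiplicative ergodic theorem*, Israel J. Math. 32 (1979).
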